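\documentclass[12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title{Two or Infinitely Many Ground States:\\ the Edwards-Anderson Spin Glass in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the set of all infinite-volume ground states of the Edwards-Anderson (EA) spin glass on $\Z^d$ with Gaussian couplings.
Arguin and Damron showed that on the half-plane this set has two or infinitely many elements, and left the same statement on $\Z^d$ open.
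We prove it in every dimension.
We also prove a sharper dichotomy: either any two ground states agree outside a set of edges of density zero, or there is a continuum of ground states, any two of which disagree on a set of the same positive density.
The analogous results hold at every positive temperature, where the number of pure states is one, two or infinity.
They all follow from the fact that two independent samples of the metastate-averaged state have a non-random edge overlap, as predicted by replica theory.
The main tool is an inequality for gradients of random convex functions.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The model and the main results}

Let $d\geq2$ and let $E$ be the set of nearest-neighbor edges of $\Z^d$. For $\sigma\in\{-1,+1\}^{\Z^d}$ and $e=\{x,y\}$, write $\sigma_e=\sigma_x\sigma_y$. The EA model has the formal Hamiltonian $-\sum_e J_e\sigma_e$. Throughout the paper the couplings $J=(J_e)_{e\in E}$ are independent standard Gaussian variables, with joint law $\nu$. The set of ground states is
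\begin{equation}\label{eq:gs}
\G(J)=\Big\{\sigma:\ \sum_{e\in\partial A}J_e\sigma_e\geq0\ \text{ for all finite }A\subset\Z^d\Big\},
\end{equation}
where $\partial A$ is the set of edges with exactly one endpoint in $A$. This set is nonempty and invariant under the flip $\sigma\mapsto-\sigma$.

\begin{thm}\label{thm:count}
In every dimension $d\geq 2$, either $|\G(J)|=2$ almost surely or $|\G(J)|=\infty$ almost surely.
\end{thm}

The second result describes how different two ground states can be. Let $\Lambda_n=[-n,n]^d\cap\Z^d$, let $u_1,\dots,u_d$ be the coordinate vectors, and put
\[
W_n=\big\{\{x,x+u_i\}:\ x\in\Lambda_n,\ 1\leq i\leq d\big\}.
\]
The interface between $\sigma$ and $\sigma'$ is $\sigma\Delta\sigma'=\{e:\sigma_e\neq\sigma'_e\}$. Its density is the limit of $|(\sigma\Delta\sigma')\cap W_n|/|W_n|$, when this limit exists.

\begin{thm}\label{thm:dichotomy}
In every dimension $d\geq2$, exactly one of the following holds.
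\begin{enumerate}
\item[(A)] Almost surely, the interface between any two ground states has density zero.
\item[(B)] There is a constant $p>0$ such that, almost surely, $\G(J)$ has a subset with the cardinality of the continuum in which the interface between any two distinct elements has density $p$.
\end{enumerate}
\end{thm}

Ground states whose interface has positive upper density are called \emph{incongruent}. Thus a single incongruent pair, produced by any boundary conditions whatever, forces the existence of a continuum of mutually incongruent ground states.

Both theorems are the zero-temperature case of a result about Gibbs states. For a finite set $\Lambda$, let $E(\Lambda)$ be the set of edges with at least one endpoint in $\Lambda$. For $0<\beta<\infty$, let $G^\tau_{\Lambda,J}$ be the probability measure on the configurations equal to $\tau$ off $\Lambda$ with
\begin{equation}\label{eq:kernel}
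G^\tau_{\Lambda,J}(\sigma)\ \propto\ \exp\Big(\beta\sum_{e\in E(\Lambda)}J_e\sigma_e\Big).
\end{equation}
The set $\G_\beta(J)$ of Gibbs states consists of the probability measures $\Gamma$ with
\begin{equation}\label{eq:dlr}
\Gamma=\int G^\tau_{\Lambda,J}\,\Gamma(d\tau)\qquad\text{for all finite }\Lambda .
\end{equation}
For $\beta=\infty$, let $G^\tau_{\Lambda,J}$ be uniform on the maximizers of the sum in \eqref{eq:kernel}, and let $\G_\infty(J)$ be the set of probability measures on $\G(J)$. The \emph{pure states} are the extreme points of $\G_\beta(J)$. At $\beta=\infty$ they are the point masses at ground states. We write $\bar\Gamma$ for the image of $\Gamma$ under the flip, and
\[
D_n(\Gamma,\Gamma')=\frac1{|W_n|}\sum_{e\in W_n}\big(\Gamma(\sigma_e)-\Gamma'(\sigma_e)\big)^2 .
\]

We will see in Proposition~\ref{prop:M} that there is exactly one measurable, translation-covariant choice $J\mapsto\mu_J\in\G_\beta(J)$, up to null sets. It is therefore the barycenter of every translation-covariant metastate, often called the \emph{metastate-averaged state}. Put $m_e=m_e(J)=\mu_J(\sigma_e)$.

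\begin{thm}\label{thm:allbeta}
Let $d\geq2$ and $0<\beta\leq\infty$. The number of pure states is almost surely constant, and equals $1$, $2$ or $\infty$. Moreover, exactly one of the following holds.
\begin{enumerate}
\item[(A)] Almost surely, $\mu_J=\frac12(\gamma+\bar\gamma)$ for a pure state $\gamma$, possibly with $\gamma=\bar\gamma$, and
\[
\lim_{n\to\infty}\ \sup_{\Gamma\in\G_\beta(J)}D_n(\Gamma,\gamma)=0 .
\]
\item[(B)] There is a constant $D>0$ such that, almost surely, the pure state decomposition of $\mu_J$ has no atoms, and there is a set of pure states with the cardinality of the continuum in which $D_n(\gamma,\gamma')\to D$ for any two distinct elements.
\end{enumerate}
\end{thm}

The heart of the paper is the next theorem. Let $Q_L(t)$ be the expected edge overlap between two configurations on the torus of side $2L+1$, drawn independently from the Gibbs measures with couplings $J$ and $e^{-t}J+\sqrt{1-e^{-2t}}\,J'$, where $J'$ is an independent copy of $J$.

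\begin{thm}\label{thm:overlap}
Let $d\geq2$ and $0<\beta\leq\infty$. Then
\begin{equation}\label{eq:cluster}
\lim_{n\to\infty}\frac1{|W_n|^2}\sum_{e,e'\in W_n}\E\Big[\big(\mu_J(\sigma_e\sigma_{e'})-m_em_{e'}\big)^2\Big]=0 .
\end{equation}
If $\sigma,\sigma'$ are independent samples of $\mu_J$, then almost surely
\begin{equation}\label{eq:q}
\lim_{n\to\infty}\frac1{|W_n|}\sum_{e\in W_n}\sigma_e\sigma'_e\ =\ q:=\lim_{t\downarrow0}\lim_{L\to\infty}Q_L(t).
\end{equation}
\end{thm}

At zero temperature the proof gives $p=(1-q)/2$, and (A) holds exactly when $q=1$. So incongruent ground states exist if and only if the edge overlap is chaotic under an arbitrarily small perturbation of the couplings.

We do not determine which alternative occurs in a given dimension. In particular, we do not prove that $|\G(J)|=2$ on $\Z^2$. Our arguments also use the Gaussian law, whereas the half-plane theorem of \cite{AD14} allows any continuous law with full support.

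\subsection{Previous results}

The competing theories of short-range spin glasses disagree on the number of states. The droplet theory predicts a single pair in all dimensions \cite{FH86}. Replica symmetry breaking predicts infinitely many incongruent states, at least in high dimensions; see \cite{NRS,Read14}.

Arguin and Damron \cite{AD14} proved the two-or-infinity theorem on $\Z\times\mathbb N$ and developed tools aimed at $\Z^d$. Their proof builds on \cite{NS01,ADNS10}. It analyzes interfaces as dual paths attached to the boundary, so it needs both planarity and the boundary. For the disordered ferromagnet, the two-or-infinity theorem on $\Z^d$ is due to Wehr \cite{Wehr97}. The planar ferromagnet was recently shown to have exactly two ground states, under a moment assumption, through the absence of bigeodesics \cite{OpenAI26}.

Most other rigorous work concerns metastates \cite{AW90,NS97}, which need not charge every ground state. Newman and Stein \cite{NS25} prove that in $d=2$ a translation-covariant zero-temperature metastate is carried by one pair. In general dimension they exclude certain space-filling excitations \cite{NS25,NS26}. There, metastates carried by finitely or countably many pairs remain possible and are treated as separate cases. At positive temperature, the structure of states drawn from a metastate is studied in \cite{AD11,NRS22,Read24}.

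Newman and Stein argued heuristically that a many-state picture must have uncountably many states \cite{NS05}. Read \cite{Read14} deduced from replica theory that the overlap in the metastate-averaged state takes a single value. Theorems~\ref{thm:allbeta} and~\ref{thm:overlap} prove these two predictions for edge overlaps, without assuming either picture.

The closest rigorous results to Theorem~\ref{thm:overlap} are those of Chatterjee \cite{Ch09} and Chen and Panchenko \cite{CP14}. They show that the edge overlap between two finite systems with slightly different couplings has small \emph{thermal} fluctuations. In \eqref{eq:q} the two samples have the same couplings, and the fluctuations that must be excluded come from the choice of state at infinity. A relation between disorder chaos and incongruence was found in \cite{ANS19}.

Our proof has two parts. The first uses the classical gauge transformation \cite{Nish}: the variables $J_e\sigma_e$ have a strongly log-concave law that does not depend on the boundary condition. Combined with a Hermite expansion, in the spirit of \cite{Ch23}, this shows that a small noise on the couplings of a large box makes the system forget the outside. After the noise is averaged, every state looks like $\mu_J$. Hence the deviation of a state from $\mu_J$ is highly sensitive to noise, although the mean $m_e$, being a fixed measurable function, is not.

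The second part uses convexity. The edge variables of a state form the gradient of a convex function of the couplings, and positive semidefinite Hessians cannot cancel in an average. We turn this into an inequality, Proposition~\ref{prop:convex}, which says that noise-sensitive fluctuations with a stable mean must be nearly orthogonal. This is impossible if there are finitely many states and at least two pairs. The proof uses stochastic calculus in the manner of Eldan \cite{Eldan18}.

Section~\ref{sec:elementary} contains the estimates that are uniform over all states. Section~\ref{sec:measure} studies the measure $\mu_J$ and its dependence on distant couplings. The convexity inequality and the four theorems are proved in Section~\ref{sec:main}.

\section{Elementary properties of the set of states}\label{sec:elementary}

From now on $d\geq2$ and $\beta\in(0,\infty]$ are fixed. We write $J_U$ for the restriction of $J$ to an edge set $U$, and $e_i=\{0,u_i\}$.

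\subsection{Measurability and pure states}

The set $\G_\beta(J)$ is nonempty, compact and convex, and $\{(J,\Gamma):\Gamma\in\G_\beta(J)\}$ is closed. Therefore, for a local function $\varphi$ of the spins,
\begin{equation}\label{eq:usc}
J\mapsto\max_{\Gamma\in\G_\beta(J)}\Gamma(\varphi)\quad\text{is upper semicontinuous, hence Borel.}
\end{equation}

We discard the null set of $J$ for which some finite nontrivial signed sum of couplings vanishes. At $\beta=\infty$ the maximizers in \eqref{eq:kernel} are then unique, and $G^\sigma_{\Lambda,J}=\delta_\sigma$ for $\sigma\in\G(J)$. So \eqref{eq:dlr} holds for all $\beta$.

We use the following standard facts \cite[Chapter~7]{Georgii}, which are trivial at $\beta=\infty$. If $\Gamma\in\G_\beta(J)$, then for $\Gamma$-almost every $\sigma$ the limit
\begin{equation}\label{eq:pure}
\gamma^\sigma_J=\lim_{n\to\infty}G^\sigma_{\Lambda_n,J}
\end{equation}
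exists and is a pure state. It is a version of the conditional law of $\Gamma$ given the tail $\sigma$-algebra, so translating the boxes does not change it, almost surely. The formula $\Gamma=\int\gamma^\sigma_J\,\Gamma(d\sigma)$ is the unique representation of $\Gamma$ as a mixture of pure states.

For $\beta<\infty$ and finitely supported $y\in\R^E$, let $\mathcal L_y\Gamma$ be the probability measure with density proportional to $\exp(\beta\sum_ey_e\sigma_e)$ with respect to $\Gamma$. The map $\mathcal L_y$ sends $\G_\beta(J)$ into $\G_\beta(J+y)$.

\begin{lem}\label{lem:laplace}
Let $\beta<\infty$ and let $\gamma,\gamma'\in\G_\beta(J)$ be pure. If $\mathcal L_y\gamma(\sigma_e)=\mathcal L_y\gamma'(\sigma_e)$ for all $e$ and all finitely supported $y$ with rational entries, then $\gamma'\in\{\gamma,\bar\gamma\}$.
\end{lem}

\begin{proof}
For a finite edge set $U$, the logarithmic Laplace transforms of $(\sigma_e)_{e\in U}$ under $\gamma$ and $\gamma'$ have the same gradient on a dense set. Hence the two laws of $(\sigma_e)_{e\in E}$ agree. The edge variables determine $\sigma$ up to a flip, so $\gamma+\bar\gamma=\gamma'+\bar\gamma'$. Uniqueness of the pure state decomposition finishes the proof.
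\end{proof}

\subsection{An estimate for all boundary conditions}

\begin{lem}\label{lem:gauge}
Fix a finite set $\Lambda$ and a configuration $\tau$. Sample $J$ from $\nu$ and $\sigma$ from $G^\tau_{\Lambda,J}$, and let $X=(J_e\sigma_e)_{e\in E(\Lambda)}$. Then $\sigma|_\Lambda$ is uniform and independent of $X$, and the law of $X$ does not depend on $\tau$. For every $1$-Lipschitz function $\Psi$ on Euclidean space and every $\lambda\in\R$,
\begin{equation}\label{eq:herbst}
\E\, e^{\lambda(\Psi(X)-\E\Psi(X))}\leq e^{\lambda^2/2}.
\end{equation}
\end{lem}

\begin{proof}
Let $\beta<\infty$. Every configuration equal to $\tau$ off $\Lambda$ is obtained from $\sigma$ by flipping a unique set $A\subset\Lambda$. Hence $G^\tau_{\Lambda,J}(\sigma)=\rho(X)$, where
\[
\rho(x)=\Big(\sum_{A\subset\Lambda}\exp\Big(-2\beta\sum_{e\in\partial A}x_e\Big)\Big)^{-1}.
\]
For fixed $\sigma$, the map $J_{E(\Lambda)}\mapsto X$ preserves the standard Gaussian measure. So, for each value of $\sigma|_\Lambda$, the joint density with respect to that measure is $\rho$. This gives the first assertions and shows that $X$ has density $2^{|\Lambda|}\rho$.

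The function $-\log\rho$ is convex. A probability density $e^{-V}$ with $\nabla^2V\succeq I$ satisfies \eqref{eq:herbst}, by the Bakry-\'Emery criterion and the Herbst argument \cite[Section~5.1]{Ledoux}. As $\beta\to\infty$, the densities are bounded by $2^{|\Lambda|}$ and converge almost everywhere to the corresponding density for $\beta=\infty$. That case follows by dominated convergence.
\end{proof}

A \emph{test function of range $r$} is a bounded function $f(J,\sigma)$ that depends only on the spins in $\Lambda_r$ and on the couplings of edges with both endpoints in $\Lambda_r$, and is Lipschitz in these couplings. Let $f_x$ be its translate by $x$. For $x\in\Lambda_{n-r}$, the number
\[
c_{n,x}=\int\nu(dJ)\,G^\tau_{\Lambda_n,J}(f_x)
\]
does not depend on $\tau$. Indeed $J_e=X_e\sigma_e$, so $f_x$ is a function of $(X,\sigma|_{\Lambda_n})$ and Lemma~\ref{lem:gauge} applies.

\begin{prop}\label{prop:uniform}
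For each test function $f$ of range $r$ there is a constant $C$ with the following property. For $n>r$ and deterministic numbers $s_x\in[-1,1]$, the random variable
\[
S=\max_\tau\ G^\tau_{\Lambda_n,J}\Big(\Big|\sum_{x\in\Lambda_{n-r}}s_x(f_x-c_{n,x})\Big|\Big)
\]
satisfies
\[
\E S\leq Cn^{d-1/2},\qquad \nu\big(S>Cn^{d-1/2}\big)\leq e^{-n^{d-1}} .
\]
\end{prop}

\begin{proof}
Fix $\tau$ and regard $\Phi=\sum_xs_x(f_x-c_{n,x})$ as a function of $(X,\sigma|_{\Lambda_n})$. It has mean zero. Each variable enters a bounded number of terms. By Cauchy-Schwarz, $\Phi$ is therefore $C_1n^{d/2}$-Lipschitz in $X$ for fixed spins. Changing one spin with $X$ fixed changes $\Phi$ by at most $C_1$.

Apply \eqref{eq:herbst} conditionally on the spins. Then apply the bounded differences inequality \cite{McD} to the conditional mean, which is a function of independent spins. This gives
\[
\int\nu(dJ)\,G^\tau_{\Lambda_n,J}(e^{\lambda\Phi})\leq\exp(C_2\lambda^2n^d),\qquad\lambda\in\R .
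\]
Only the values of $\tau$ at the $2d(2n+1)^{d-1}$ sites adjacent to $\Lambda_n$ matter. Jensen's inequality and a sum over these values give
\[
\E e^{\lambda S}\leq 2\cdot2^{2d(2n+1)^{d-1}}\exp(C_2\lambda^2n^d),\qquad \lambda>0 .
\]
For $\lambda=n^{-1/2}$ the right side is at most $\exp(C_3n^{d-1})$. The two claims follow from the inequalities of Jensen and Markov, with $C=C_3+1$.
\end{proof}

\section{The invariant measure on the set of states}\label{sec:measure}

\subsection{Properties of the measure}

Identify the torus $(\Z/(2L+1)\Z)^d$ with $\Lambda_L$ and its edges with $W_L$. Let $G_{L,J}$ be its Gibbs measure with couplings $J_{W_L}$. At $\beta=\infty$ this is the uniform measure on the energy minimizers. Let $M_L=\nu(dJ)\,G_{L,J}(d\sigma)$, with $\sigma$ extended periodically, and put
\[
m^L_e=G_{L,J}(\sigma_e),\qquad F_L(J)=\frac1\beta\log\sum_\sigma\exp\Big(\beta\sum_{e\in W_L}J_e\sigma_e\Big).
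\]
At $\beta=\infty$, $F_L$ is the maximum of $\sum_{e\in W_L} J_e\sigma_e$. The function $F_L$ is convex, and $\partial F_L/\partial J_e=m^L_e$ almost everywhere.

\begin{prop}\label{prop:M}
There is exactly one translation-invariant probability measure of the form $M=\nu(dJ)\,\mu_J(d\sigma)$ with $\mu_J\in\G_\beta(J)$ almost surely. It is ergodic and invariant under the flip, and $M_L\to M$ weakly. For every test function $f$, almost surely,
\begin{equation}\label{eq:lln}
\lim_{n\to\infty}\ \sup_{\Gamma\in\G_\beta(J)}\Gamma\Big(\Big|\frac1{|\Lambda_n|}\sum_{x\in\Lambda_n}f_x-M(f)\Big|\Big)=0 .
\end{equation}
\end{prop}

\begin{proof}
The sequence $(M_L)$ is tight. Any limit point has first marginal $\nu$. It is translation invariant, since $M_L(f_x)=M_L(f)$ for large $L$. For $\beta<\infty$, equation \eqref{eq:dlr} passes to the limit because $G^\tau_{\Lambda,J}$ is local and continuous in $(J,\tau)$. For $\beta=\infty$, the inequalities in \eqref{eq:gs} define closed sets and so pass to the limit. This proves existence.

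Let $M$ be any measure of the stated form, and let $c_n$ be the average of $c_{n,x}$ over $\Lambda_{n-r}$. By \eqref{eq:dlr}, translation invariance and Proposition~\ref{prop:uniform} with $s_x=1$,
\[
|M(f)-c_n|\leq \E S/|\Lambda_{n-r}|\longrightarrow0 .
\]
Since $c_n$ does not depend on $M$ and test functions determine measures, $M$ is unique. Convergence of $M_L$ and flip invariance follow.

The tail bound in Proposition~\ref{prop:uniform}, the Borel-Cantelli lemma and \eqref{eq:dlr} give \eqref{eq:lln}. Taking $\Gamma=\mu_J$ shows that spatial averages of test functions converge to constants in $L^1(M)$. Test functions are dense in $L^1(M)$, so $M$ is ergodic.
\end{proof}

Convergence of $M_L$ implies that $G_{L,J}(\varphi)\to\mu_J(\varphi)$ weakly in $L^2(\nu)$ for every local function $\varphi$ of the spins. Convexity improves this after conditioning on finitely many couplings.

\begin{lem}\label{lem:strong}
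If $U$ is a finite set of edges and $e\in U$, then $\E[m^L_e\mid J_U]\to\E[m_e\mid J_U]$ in $L^2(\nu)$.
\end{lem}

\begin{proof}
The vector $(\E[m^L_e\mid J_U])_{e\in U}$ is almost everywhere the gradient of the convex function $\E[F_L\mid J_U]$ on $\R^U$. Normalize these functions to vanish at the origin. They are uniformly Lipschitz, so every subsequence has a further subsequence converging locally uniformly to a convex function. Along it the gradients converge almost everywhere \cite[Theorems~24.5 and~25.5]{Rock}, hence in $L^2$. The weak convergence identifies the limit.
\end{proof}

\subsection{Dependence on distant couplings}

\begin{lem}\label{lem:far}
Let $h\in L^2(\nu)$ depend on finitely many couplings, and let $e=e_i$. Then
\[
\lim_{R\to\infty}\ \limsup_{L\to\infty}\ \Var\big(\E[m^L_eh\mid J_{E\setminus W_R}]\big)=0 .
\]
\end{lem}

\begin{proof}
The square root of the variance is a $1$-Lipschitz function of $h\in L^2(\nu)$. So we may assume that $h$ is bounded and Lipschitz. Then $f=\sigma_eh(J)$ is a test function, of range $r$ say.

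Take $n>2r$ and $L>2n+2$, and let $\xi$ be the collection of couplings outside $E(\Lambda_n)$. Given $\xi$, the couplings on $E(\Lambda_n)$ are still standard Gaussian. Also, $G_{L,J}$ restricted to $\Lambda_n$ is a mixture of the measures $G^\tau_{\Lambda_n,J}$. We may therefore apply Proposition~\ref{prop:uniform} conditionally on $\xi$, with $s_x$ the sign of $M_L[f_x\mid\xi]-c_{n,x}$. This gives
\[
\sum_{x\in\Lambda_{n-r}}\big|M_L[f_x\mid\xi]-c_{n,x}\big|\leq Cn^{d-1/2}.
\]
Hence some deterministic $x\in\Lambda_{n-r}$ satisfies $\E|M_L[f_x\mid\xi]-c_{n,x}|\leq C'n^{-1/2}$.

Translate the torus by $-x$. The image of $E(\Lambda_n)$ lies in $W_R$ for every $R\geq2n+1$. The conditional Jensen inequality then gives
\[
\E\big|\E[m^L_eh\mid J_{E\setminus W_R}]-c_{n,x}\big|\leq C'n^{-1/2}.
\]
As $f$ is bounded, the variance is at most $C''n^{-1/2}$, and $n$ was arbitrary.
\end{proof}

For $W\subset E$, let $P^W_t$ be the Ornstein-Uhlenbeck semigroup acting on the couplings in $W$. That is, $P^W_tg(J)$ is the expectation of $g$ when $J_W$ is replaced by $e^{-t}J_W+\sqrt{1-e^{-2t}}Z$, with $Z$ an independent standard Gaussian vector. Put $P_t=P^E_t$.

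Let $(H_\alpha)$ be the orthonormal basis of $L^2(\nu)$ formed by products of Hermite polynomials, indexed by finitely supported $\alpha\in\{0,1,2,\dots\}^E$. With $|\alpha|_W=\sum_{e\in W}\alpha_e$, we have $P^W_tH_\alpha=e^{-t|\alpha|_W}H_\alpha$.

The next result is the precise sense in which noise inside a box makes the system forget the outside. No noise is applied outside $W$.

\begin{prop}\label{prop:forget}
For every $t>0$ and $\eta>0$ there is $R$ such that, for every edge $e=\{x,x+u_i\}$ and every edge set $W\supset x+W_R$,
\[
\limsup_{L\to\infty}\big\|P^W_tm^L_e-P_tm_e\big\|_{L^2(\nu)}\leq\eta .
\]
\end{prop}

\begin{proof}
We write the proof for $x=0$. The radii below are chosen in terms of quantities invariant under translations of the torus, so the same $R$ works for every $x$.

Expand $m^L_e=\sum_\alpha a_L(\alpha)H_\alpha$ and $m_e=\sum_\alpha a(\alpha)H_\alpha$. Both have norm at most one, and $a_L(\alpha)\to a(\alpha)$ for each $\alpha$. Fix an integer $k$ and $\theta>0$.

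We choose radii $0=R_0<R_1<\dots<R_{k+1}$ inductively. Let $I_j$ be the set of $\alpha$ such that $|\alpha|_{W_{R_j}}\leq k$, $\alpha$ vanishes on the shell $W_{R_{j+1}}\setminus W_{R_j}$, and $\alpha$ does not vanish identically outside $W_{R_{j+1}}$. Then
\[
\sum_{\alpha\in I_j}a_L(\alpha)^2=\sum_{\alpha'}\Var\big(\E[m^L_eH_{\alpha'}\mid J_{E\setminus W_{R_{j+1}}}]\big),
\]
where $\alpha'$ ranges over the finitely many indices supported in $W_{R_j}$ with $|\alpha'|_E\leq k$. By Lemma~\ref{lem:far}, given $R_j$ we can choose $R_{j+1}$ so that the limsup in $L$ of this sum is at most $\theta/(k+1)$.

Put $R=R_{k+1}$ and divide all indices into three classes.
\begin{enumerate}
\item The indices supported in $W_R$ with $|\alpha|_{W_R}\leq k$. There are finitely many. Their contributions to $P^W_tm^L_e$ converge to their contributions to $P_tm_e$.
\item The indices with $|\alpha|_{W_R}>k$. They contribute at most $e^{-2tk}$ to the squared norm of either function.
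\item The indices with $|\alpha|_{W_R}\leq k$ that are not supported in $W_R$. Each vanishes on at least one of the $k+1$ shells, so it belongs to some $I_j$. Thus the limsup of $\sum a_L(\alpha)^2$ over this class is at most $\theta$. By Fatou's lemma, $\sum a(\alpha)^2$ over the class is also at most $\theta$.
\end{enumerate}
The limsup in the statement is therefore at most $2(e^{-2tk}+\theta)^{1/2}$. Take $k$ large and $\theta$ small.
\end{proof}

\section{The main results on $\Z^d$}\label{sec:main}

\subsection{Preliminaries: random convex functions}

This subsection does not refer to the lattice. We write $\|\cdot\|_{\HS}$ and $\langle\cdot,\cdot\rangle$ for the Hilbert-Schmidt norm and inner product. We will use that $0\leq\tr(PQ)\leq\tr(P'Q')$ whenever $0\preceq P\preceq P'$ and $0\preceq Q\preceq Q'$.

Let $V\subset\R^N$ be a finite set of vectors of length at most $K$, and let $b\in(0,\infty]$. Let $c:V\to\R$ be a random function and $Z$ an independent standard Gaussian vector in $\R^N$. Given $(c,Z)$, draw $v\in V$ with probability proportional to
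\[
\exp\big(b(Z\cdot v+c(v))\big).
\]
If $b=\infty$, let $v$ be the almost surely unique maximizer of $Z\cdot v+c(v)$. Put $\hat v=\E[v\mid c]$.

\begin{prop}\label{prop:convex}
Let $\delta=\E\big|\E[v-\hat v\mid Z]\big|^2$. Then
\[
\E\,\big\|\E[(v-\hat v)(v-\hat v)^T\mid Z]\big\|_{\HS}^2\ \leq\ 76K^3\sqrt\delta+2K^2b^{-2}.
\]
\end{prop}

The point is that the constants do not depend on $N$. A small conditional mean forces a small conditional second moment matrix, even though the trace of that matrix may be of order $K^2$.

\begin{proof}
Let $F(z)=b^{-1}\log\sum_{v\in V}\exp(b(z\cdot v+c(v)))$, or $F(z)=\max_v(z\cdot v+c(v))$ if $b=\infty$. This is a random convex function with $|\nabla F|\leq K$. Put $f=\nabla F(Z)-\hat v$. Then $f=\E[v-\hat v\mid c,Z]$, so $\delta=\E|\E[f\mid Z]|^2\leq K^2$. Moreover,
\begin{equation}\label{eq:split}
\E[(v-\hat v)(v-\hat v)^T\mid c,Z]=ff^T+b^{-1}\nabla^2F(Z),
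\end{equation}
where the last term is absent if $b=\infty$. We bound the two terms separately.

\medskip\noindent\emph{The first term.}
Write $Z=B_1$ for a standard Brownian motion $B$ independent of $c$. Let $c'$ be an independent copy of $c$. A prime denotes an object built from $c'$ and the same $B$. For any integrable vector or matrix $Y=Y(c,B)$,
\begin{equation}\label{eq:replica}
\big\|\E[Y\mid B]\big\|_{\HS}^2=\E[\langle Y,Y'\rangle\mid B].
\end{equation}
We work in the filtration $(\mathcal F_t)$ generated by $c$, $c'$ and $B$ up to time $t$.

For $t<1$, let $F_t(z)$ be the average of $F(z+\sqrt{1-t}\,\zeta)$ over a standard Gaussian vector $\zeta$. Set
\[
f_t=\nabla F_t(B_t)-\hat v=\E[f\mid\mathcal F_t],\qquad A_t=\nabla^2F_t(B_t).
\]
Then $f_0=0$, $|f_t|\leq2K$, and $f_t=\int_0^tA_s\,dB_s$. The matrices $A_t$ are positive semidefinite and form a martingale on $[0,1)$. For a unit vector $u$, Gaussian integration by parts gives
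\[
u^TA_tu=(1-t)^{-1/2}\,\E_\zeta\big[(u\cdot\zeta)\,u\cdot\nabla F(B_t+\sqrt{1-t}\,\zeta)\big]\leq K(1-t)^{-1/2}.
\]
Consequently,
\begin{equation}\label{eq:A2}
A_t^2\preceq\frac{K}{\sqrt{1-t}}\,A_t,\qquad
\E\Big[\int_t^1A_s^2\,ds\ \Big|\ \mathcal F_t\Big]\preceq2K\sqrt{1-t}\,A_t ,
\end{equation}
the second bound following from the first and the martingale property. By \eqref{eq:replica} and the It\^o isometry,
\begin{equation}\label{eq:delta}
\delta=\E[f\cdot f']=\E\int_0^1\tr(A_tA'_t)\,dt .
\end{equation}
The integrand is nonnegative, which is where convexity is essential.

It\^o's formula gives $ff^T=S+S^T+T$, where
\[
S=\int_0^1(A_t\,dB_t)\,f_t^T,\qquad T=\int_0^1A_t^2\,dt .
\]
By the It\^o isometry, the nonnegativity just noted, and \eqref{eq:delta},
\[
\E\langle S,S'\rangle=\E\int_0^1\tr(A_tA'_t)\,(f_t\cdot f'_t)\,dt\leq4K^2\delta .
\]
By symmetry between $c$ and $c'$, and both bounds in \eqref{eq:A2},
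\[
\E\langle T,T'\rangle=2\,\E\int_0^1\tr\Big((A'_t)^2\int_t^1A_s^2\,ds\Big)dt\leq4K^2\,\E\int_0^1\tr(A'_tA_t)\,dt=4K^2\delta .
\]
By \eqref{eq:replica}, each of $\E[S\mid B]$, $\E[S^T\mid B]$ and $\E[T\mid B]$ has $L^2$ norm at most $2K\sqrt\delta$. Since $\E[ff^T\mid B]=\E[ff^T\mid Z]$, we conclude that
\begin{equation}\label{eq:first}
\E\big\|\E[ff^T\mid Z]\big\|_{\HS}^2\leq36K^2\delta\leq36K^3\sqrt\delta .
\end{equation}

\medskip\noindent\emph{The second term.}
Let $b<\infty$ and $g(z)=\E[\nabla F(z)-\hat v]$. Then $\E|g(Z)|^2=\delta$ and $\nabla g(Z)=\E[\nabla^2F(Z)\mid Z]$. The tensor $\nabla^3F$ is $b^2$ times the third central moment of a vector of length at most $K$. Hence $\|\nabla^2g\|_{\HS}\leq2b^2K^3$.

Let $g_k$ be the component of $g$ of Hermite degree $k$. Using $k\leq1+\sqrt{k(k-1)}$ and Cauchy-Schwarz,
\[
\E\|\nabla g(Z)\|_{\HS}^2=\sum_kk\|g_k\|^2\leq\delta+\sqrt\delta\,\Big(\sum_kk(k-1)\|g_k\|^2\Big)^{1/2}.
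\]
The last sum equals $\E\|\nabla^2g(Z)\|_{\HS}^2$. Therefore
\begin{equation}\label{eq:second}
b^{-2}\,\E\|\nabla g(Z)\|_{\HS}^2\leq K^2b^{-2}+2K^3\sqrt\delta .
\end{equation}
Combining \eqref{eq:split}, \eqref{eq:first} and \eqref{eq:second} proves the proposition.
\end{proof}

\subsection{The overlap is constant}

\begin{proof}[Proof of \eqref{eq:cluster}]
Fix $t>0$ and $n$. Put $W=W_n$, $w=|W|$, $\e=\sqrt{1-e^{-2t}}$ and $b=\e\beta$. For a random vector $u\in\R^W$ and a random $W\times W$ matrix $C$, use the normalized norms
\[
N(u)=\big(w^{-1}\E|u|^2\big)^{1/2},\qquad N(C)=w^{-1}\big(\E\|C\|_{\HS}^2\big)^{1/2}.
\]
Write $m=(m_e)_{e\in W}$ and $m^L=(m^L_e)_{e\in W}$. Let $\mathcal C_n$ be the covariance matrix of $(\sigma_e)_{e\in W}$ under $\mu_J$. We must show that $N(\mathcal C_n)\to0$.

Realize the couplings in $W$ as
\[
J_W=e^{-t}Y+\e Z,
\]
where $Y$ and $Z$ are independent standard Gaussian vectors, independent of the other couplings. For $L>n+1$, sample $\sigma$ from $G_{L,J}$ and set
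\[
v=(\sigma_e)_{e\in W},\qquad \hat v=\E[v\mid Y,J_{E\setminus W}].
\]

\medskip\noindent\emph{Step 1: $\hat v$ is close to $m$.}
Let $\hat J$ be $J$ with $J_W$ replaced by $Y$. It has law $\nu$, and $\hat v_e=(P^W_tm^L_e)(\hat J)$. Define
\[
\omega(t)^2=\max_{1\leq i\leq d}\ \sum_\alpha(1-e^{-t|\alpha|_E})\,\E[m_{e_i}H_\alpha]^2 ,
\]
which tends to zero as $t\downarrow0$. By the Hermite expansion and translation covariance, every edge $e$ satisfies
\[
\|P_tm_e-m_e\|_2\leq\omega(t),\qquad\|m_e(\hat J)-m_e(J)\|_2\leq\sqrt2\,\omega(t).
\]
For fixed $R$, the fraction of edges $\{x,x+u_i\}\in W_n$ with $x+W_R\not\subset W_n$ tends to zero. Hence, by Proposition~\ref{prop:forget}, the quantity $\kappa_n=\limsup_{L}N(\hat v-m)$ satisfies
\begin{equation}\label{eq:kappa}
\limsup_{n\to\infty}\kappa_n\leq3\,\omega(t).
\end{equation}

\medskip\noindent\emph{Step 2: the convexity inequality.}
Fix a finite edge set $U\supset W$ and take $L$ large. Put $m^U=\E[m\mid J_U]$ and $\kappa=N(\hat v-m^U)$. Let $\mathcal H$ be the $\sigma$-algebra generated by $Y$, $Z$ and $J_{U\setminus W}$. Given $J_U$, the pair $(J,\sigma)$ is independent of $Y$. So for functions of $(J,\sigma)$, conditioning on $\mathcal H$ is the same as conditioning on $J_U$.

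Condition on $Y$ and $J_{U\setminus W}$. Let $V$ be the set of possible values of $v$, each of which has length $K=\sqrt w$. Sum out the spin configurations with a given value of $v$, or maximize over them if $\beta=\infty$. This shows that $v$ has the law considered in Proposition~\ref{prop:convex}, with $b=\e\beta$. The random function $c$ is determined by $J_{E\setminus U}$, which is independent of $Z$, and $\E[v\mid c]$ is our $\hat v$.

The corresponding $\delta$ depends on $(Y,J_{U\setminus W})$, and
\[
(w^{-1}\E\delta)^{1/2}=N\big(\E[v-\hat v\mid\mathcal H]\big)\leq N\big(\E[m^L\mid J_U]-m^U\big)+\kappa .
\]
By Lemma~\ref{lem:strong}, the first term on the right is $o(1)$ as $L\to\infty$. Proposition~\ref{prop:convex} and Jensen's inequality give
\begin{equation}\label{eq:applied}
N\big(\E[(v-\hat v)(v-\hat v)^T\mid\mathcal H]\big)^2\leq76\,\kappa+\frac2{wb^2}+o(1).
\end{equation}

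\medskip\noindent\emph{Step 3: passing to the limit.}
For vectors $u,u'$ of length at most $2\sqrt w$, we have $\|uu^T-u'u'^T\|_{\HS}\leq4\sqrt w\,|u-u'|$. So replacing $\hat v$ by $m^U$ in \eqref{eq:applied} changes the norm by at most $4\kappa$:
\[
N\big(\E[(v-m^U)(v-m^U)^T\mid J_U]\big)\leq\Big(76\,\kappa+\frac2{wb^2}+o(1)\Big)^{1/2}+4\kappa .
\]
As $L\to\infty$, the matrix on the left converges weakly in $L^2(\nu)$ to the same conditional expectation computed under $M$. The norm is weakly lower semicontinuous, and $\limsup_L\kappa\leq\kappa_n+N(m-m^U)$.

Now let $U\uparrow E$. By martingale convergence, $m^U\to m$ and the limiting matrix tends to $\mathcal C_n$, both in $L^2$. We obtain
\[
N(\mathcal C_n)\leq\Big(76\,\kappa_n+\frac2{|W_n|\,b^2}\Big)^{1/2}+4\kappa_n .
\]
By \eqref{eq:kappa}, $\limsup_nN(\mathcal C_n)\leq(228\,\omega(t))^{1/2}+12\,\omega(t)$. Letting $t\downarrow0$ completes the proof.
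\end{proof}

\begin{proof}[Proof of \eqref{eq:q}]
The measure $M^{(2)}=\nu(dJ)\,\mu_J(d\sigma)\,\mu_J(d\sigma')$ is translation invariant. Under it,
\begin{equation}\label{eq:R}
\mathcal R_n=\frac1{|W_n|}\sum_{e\in W_n}(\sigma_e-m_e)(\sigma'_e-m_e)\quad\text{satisfies}\quad\E\mathcal R_n^2=N(\mathcal C_n)^2\longrightarrow0 .
\end{equation}
The ergodic theorem shows that $\mathcal R_n$ converges almost surely, so its limit is zero. Since $M$ is ergodic, the averages of $m_e(\sigma_e-m_e)$ and of $m_e(\sigma'_e-m_e)$ tend to zero. The average of $m_e^2$ tends to $d^{-1}\sum_i\E m_{e_i}^2$, which is therefore the limit of the overlap.

Finally, $Q_L(t)=d^{-1}\sum_i\|P_{t/2}m^L_{e_i}\|_2^2$. By Proposition~\ref{prop:forget} with $W=E$, this converges to $d^{-1}\sum_i\|P_{t/2}m_{e_i}\|_2^2$ as $L\to\infty$. Letting $t\downarrow0$ gives $q=d^{-1}\sum_i\E m_{e_i}^2$.
\end{proof}

\subsection{Finishing the proof}

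We prove Theorem~\ref{thm:allbeta}. Sample $(J,\sigma,\sigma')$ from $M^{(2)}$. With the pure states \eqref{eq:pure}, put
\[
a_e=\gamma^\sigma_J(\sigma_e)-m_e,\qquad a'_e=\gamma^{\sigma'}_J(\sigma_e)-m_e,\qquad D=\frac2d\sum_{i=1}^d\E a_{e_i}^2 .
\]
The field $(a_e,a'_e)_e$ is stationary. Given $J$, the average of $a_ea'_e$ over $W_n$ is the conditional expectation of $\mathcal R_n$ given the tails of $\sigma$ and $\sigma'$. By \eqref{eq:R} it tends to zero in $L^2$, and by the ergodic theorem it does so almost surely. By ergodicity of $M$, the averages of $a_e^2$ and $(a'_e)^2$ tend to $D/2$. Hence
\begin{equation}\label{eq:distance}
D_n\big(\gamma^\sigma_J,\gamma^{\sigma'}_J\big)\longrightarrow D\qquad M^{(2)}\text{-almost surely.}
\end{equation}
The alternatives (A) and (B) exclude each other. We show that they correspond to $D=0$ and $D>0$, and then count the pure states.

\subsubsection{The case $D>0$}

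Let $\lambda_J$ be the law of $\gamma^\sigma_J$ under $\mu_J$, that is, the pure state decomposition of $\mu_J$. For almost every $J$, the Borel set of pairs of pure states with $D_n(\gamma,\gamma')\to D$ has full $\lambda_J\otimes\lambda_J$ measure, by \eqref{eq:distance}. It does not meet the diagonal, so $\lambda_J$ has no atoms.

We apply Mycielski's theorem \cite{Myc}. It states that if $\lambda$ is a non-atomic probability measure on a standard Borel space and $\mathcal B$ is a Borel set with $\lambda\otimes\lambda(\mathcal B)=1$, then there is a set with the cardinality of the continuum all of whose pairs of distinct elements lie in $\mathcal B$. This gives (B).

\subsubsection{The case $D=0$}

In this case
\begin{equation}\label{eq:Dzero}
\gamma^\sigma_J(\sigma_e)=m_e(J)\quad\text{for all }e,\qquad M\text{-almost surely.}
\end{equation}

We first show that $\mu_J$ is a mixture of a pure state and its flip. For $\beta=\infty$ this is immediate, since \eqref{eq:Dzero} says that $\sigma_e=m_e$.

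Let $\beta<\infty$ and let $y\in\R^E$ be finitely supported. Under $M_L$ with $L$ large, the law of $(J+y,\sigma)$ has density at most $\exp(y\cdot J+2\beta\sum_e|y_e|)$ with respect to $M_L$. This bound passes to the weak limit. So under $M$, the law of $(J+y,\sigma)$ is absolutely continuous with respect to $M$. Also $\gamma^\sigma_{J+y}=\mathcal L_y\gamma^\sigma_J$, by \eqref{eq:pure}. Thus \eqref{eq:Dzero} implies that, almost surely,
\[
\mathcal L_y\gamma^\sigma_J(\sigma_e)=m_e(J+y)\qquad\text{for all $e$ and all rational $y$.}
\]
The right side does not depend on $\sigma$. By Lemma~\ref{lem:laplace}, $\lambda_J$ is carried by a set $\{\gamma,\bar\gamma\}$.

For every $\beta$, flip invariance of $M$ now gives $\mu_J=\frac12(\gamma+\bar\gamma)$. In particular $\gamma(\sigma_e)=m_e$.

Next we compare an arbitrary state with $\gamma$. Fix $e=e_i$ and $\eta>0$. Let $g(J,\sigma)=\sigma_e$ if $\beta=\infty$, and $g(J,\sigma)=G^\sigma_{\Lambda_r,J}(\sigma_e)$ if $\beta<\infty$. By \eqref{eq:pure} and \eqref{eq:Dzero}, we can choose $r$ so that $\|g-m_e\|_{L^2(M)}\leq\eta$. Choose also a bounded Lipschitz local function $h(J)$ with $\|h-m_e\|_2\leq\eta$.

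Then $f=(g-h)^2$ is a test function with $M(f)\leq4\eta^2$. For every $\Gamma\in\G_\beta(J)$ and every $x$, equation \eqref{eq:dlr} and Jensen's inequality give
\[
\big(\Gamma(\sigma_{e+x})-h_x\big)^2\leq\Gamma(f_x).
\]
Apply \eqref{eq:lln} to $f$ and the ergodic theorem to $(h-m_e)^2$. By the triangle inequality, almost surely
\[
\limsup_{n\to\infty}\ \sup_{\Gamma\in\G_\beta(J)}\ \frac1{|\Lambda_n|}\sum_{x\in\Lambda_n}\big(\Gamma(\sigma_{e+x})-m_{e+x}\big)^2\leq9\eta^2 .
\]
Letting $\eta\to0$ along a sequence and averaging over $i$ proves (A).

\subsubsection{Counting the states}

Define
\[
\Delta_e(J)=\max_{\Gamma\in\G_\beta(J)}\Gamma(\sigma_e)-\min_{\Gamma\in\G_\beta(J)}\Gamma(\sigma_e).
\]
By \eqref{eq:usc} this is a measurable, translation-covariant function of $J$. There are two possibilities.

Suppose first that $\Delta_e=0$ almost surely for every $e$. If $\beta=\infty$, all ground states have the same edge variables, so there are exactly two. If $\beta<\infty$, then almost surely $\Delta_e(J+y)=0$ for all $e$ and all finitely supported rational $y$. By Lemma~\ref{lem:laplace} there are at most two pure states. The event that there is only one is translation invariant, and is Borel by \eqref{eq:usc}. It therefore has probability zero or one.

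Suppose instead that $\E\Delta_e^2>0$ for some $e$. By the ergodic theorem, $|W_n|^{-1}\sum_{e\in W_n}\Delta_e^2$ has a positive limit almost surely. We claim that there are almost surely infinitely many pure states. This is clear under (B). Under (A), suppose that the pure states for $J$ are $\gamma_1,\dots,\gamma_k$. Every Gibbs state is a mixture of them, so $\Delta_e\leq2\max_j|\gamma_j(\sigma_e)-m_e|$. Then
\[
\frac1{|W_n|}\sum_{e\in W_n}\Delta_e^2\leq4\sum_{j=1}^kD_n(\gamma_j,\gamma)\longrightarrow0 ,
\]
which is possible only for $J$ in a null set. This completes the proof of Theorem~\ref{thm:allbeta}.

\medskip
Theorems~\ref{thm:count} and~\ref{thm:dichotomy} are the case $\beta=\infty$. There the pure states are the point masses at ground states, there are at least two of them, and
\[
D_n(\delta_\sigma,\delta_{\sigma'})=4\,\frac{|(\sigma\Delta\sigma')\cap W_n|}{|W_n|}.
\]
Since $a_e=\sigma_e-m_e$ at zero temperature, we have $D=2(1-q)$, and so $p=(1-q)/2$. \qed

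\end{document}
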